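\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\widetilde}
\newcommand{\dbar}{\bar\partial}
\newcommand{\sI}{\mathsf I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Universal solutions of the Yang--Mills heat flow on $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
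We study the long-time behavior of the Yang--Mills heat flow on $\R^4$ for smooth finite-energy data without symmetry. For each charge $k\geq2$ and structure group $SU(r)$ with $r\geq2k$, we construct a single global solution whose $\omega$-limit set contains every instanton of charge $k$, up to translation. Its energy can be taken arbitrarily close to the topological minimum. Every bubble tree formed by these instantons then occurs along some sequence of times. For $SU(2)$, we construct solutions that alternate forever between one instanton of charge $k$ and $k$ separate bubbles. Thus both the bubbles and their number depend on the sequence of times, and soliton resolution with fixed profiles fails. The proof shows that a small change of the datum near spatial infinity moves the limiting instanton along a complexified orbit in the ADHM moduli space, and that the three complex structures of $\R^4$ together make this motion controllable.
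\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Yang--Mills heat flow
\begin{equation}\tag{YM}\label{eq:YM}
\partial_tA=-D_A^*F_A,\qquad (t,x)\in[0,\infty)\times\R^4,
\end{equation}
where $A(t)$ is an $\mathfrak{su}(r)$-valued one-form and $F_A=dA+A\wedge A$ is its curvature.

For an energy-critical flow, compactness arguments decompose the solution into rescaled stationary solutions along sequences of times. One then asks whether these bubbles are independent of the sequence, and whether the solution approaches a fixed finite collection of them, moved only by the symmetries. Jendrej, Lawrie, and Schlag posed these two questions for the harmonic map heat flow on the plane \cite{JLS}. For equivariant maps the answer is affirmative \cite{JL}.

We answer both questions in the negative for \eqref{eq:YM}. When the structure group is large enough, the failure is extreme: one solution visits the entire moduli space of instantons modulo translations.

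\subsection{Universal solutions}

With the inner product $-\tr(\xi\eta)$ on $\mathfrak{su}(r)$, the energy is
\[
\cE(A)\coloneqq\int_{\R^4}|F_A|^2dx .
\]
It is invariant under gauge transformations and conformal maps. An \emph{instanton} is a smooth finite-energy connection whose self-dual curvature $F_A^+$ vanishes. Its energy is $8\pi^2k$ for an integer $k$, the \emph{charge}. For $k\geq1$, its \emph{center} is the barycenter of $|F_A|^2dx$.

On closed four-manifolds, weak solutions and their bubbling were studied by Struwe \cite{Struwe} and Schlatter \cite{Schlatter}, and Waldron proved that smooth solutions are global \cite{Waldron19}. On the round $S^4$, Dayaprema and Waldron showed that a solution of charge $k\geq0$ and energy below $8\pi^2(k+2)$ converges smoothly to one instanton \cite{DW1}. They also proved a convergence theorem on ALE spaces \cite{DW2}. For the theory on $\R^4$ in the trivial topological class, see Oh and Tataru \cite{OT}.

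On $\R^4$, solutions need not converge. Sire, Wei, and Zheng constructed infinite-time bubbling \cite{SWZ}. With Zhou, they found $SO(4)$-equivariant solutions whose scale tends to zero, tends to infinity, or oscillates \cite{SWZZ}. These solutions are built from the charge-one instanton, and only its parameters move.

We take initial data in the space $\cA$ of smooth connections such that
\begin{equation}\label{eq:class}
\|A\|_{C^m(\R^4)}+\|F_A\|_{H^m(\R^4)}<\infty\qquad\text{for all }m\geq0.
\end{equation}
We compare two connections by the pseudometric
\begin{equation}\label{eq:dist}
d(A,A')\coloneqq\inf_u\Big\{\|F_{u(A)}-F_{A'}\|_{L^2}+\big\|e^{-\langle x\rangle}(u(A)-A')\big\|_{L^2}\Big\},
\end{equation}
where $u:\R^4\to SU(r)$ runs over smooth gauge transformations. For a global solution $A(t)$, set
\[
\omega(A)\coloneqq\Big\{\text{instantons }C:\ \liminf_{t\to\infty}d(A(t),C)=0\Big\}.
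\]

\begin{thm}[Universal solutions]\label{thm:main}
Let $k\geq2$, $r\geq2k$, and $\eps>0$. There exists an $SU(r)$ connection $A_0\in\cA$ with $\cE(A_0)<8\pi^2k+\eps$ such that the solution $A(t)$ of \eqref{eq:YM} is global, $\cE(A(t))\to8\pi^2k$, and $\omega(A)$ contains every $SU(r)$ instanton of charge $k$ centered at the origin.
\end{thm}

The first term in \eqref{eq:dist} is scale invariant, so the theorem also covers degenerating sequences of instantons.

\begin{cor}[Realization of bubble trees]\label{cor:trees}
Let $A(t)$ be as in Theorem~\ref{thm:main}. For every sequence $C_n$ of instantons of charge $k$ centered at the origin, there are $t_n\to\infty$ with $d(A(t_n),C_n)\to0$. In particular, if $0\leq j\leq k$ and $a_1,\ldots,a_k\in\R^4$ have sum zero, then along some $t_n\to\infty$,
\begin{equation}\label{eq:measures}
|F_{A(t_n)}|^2dx\rightharpoonup8\pi^2\sum_{i\leq j}\delta_{a_i}+\sum_{i>j}\frac{48\,dx}{(1+|x-a_i|^2)^4}.
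\end{equation}
\end{cor}

\subsection{The structure group $SU(2)$}

Our second result has no restriction relating the rank to the charge. Fix distinct points $a_1,\ldots,a_k\in\R^4$. Let $C_\rho$ be the 't~Hooft instanton with these centers and common size $\rho>0$; it is defined in \eqref{eq:tHooft}.

\begin{thm}[Oscillation of the number of bubbles]\label{thm:SU2}
Let $k\geq2$ and $\eps>0$. There exists an $SU(2)$ connection $A_0\in\cA$ with $\cE(A_0)<8\pi^2k+\eps$ such that the solution $A(t)$ is global and $C_\rho\in\omega(A)$ for every $\rho>0$. Consequently, there are $t_n,t_n'\to\infty$ with
\[
d(A(t_n),C_1)\to0,\qquad |F_{A(t_n')}|^2dx\rightharpoonup8\pi^2\sum_{i=1}^k\delta_{a_i}.
\]
\end{thm}

\subsection{Discussion of the results}

\begin{rem}[Failure of soliton resolution]
For the solutions above, there are no nontrivial instantons $C^{(1)},\ldots,C^{(N)}$ and similarities $\phi_j(t)$ of $\R^4$, with pairwise decoupled positions or scales, such that
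\[
|F_{A(t)}|^2-\sum_{j=1}^N|F_{\phi_j(t)^*C^{(j)}}|^2\to0\quad\text{in }L^1 .
\]
Indeed, along a sequence on which $A(t)$ converges to an instanton, all $\phi_j$ stay in a compact set. Decoupling then forces $N=1$. But a single rescaled profile cannot converge to $k\geq2$ distinct Dirac masses.
\end{rem}

\begin{rem}[Related work]
Gustafson, Nakanishi, and Tsai discovered that a finite-energy tail can move the scale of a bubble arbitrarily far, for the $2$-equivariant harmonic map heat flow \cite{GNT}. The work \cite{SWZZ} is the equivariant Yang--Mills counterpart and is the closest predecessor of this paper. The idea of producing nonconvergence by successive changes of the datum at larger and larger radii appears in Pol\'a\v cik and Yanagida \cite{PY}. For other examples of nonunique profiles, see Topping \cite{Topping} for harmonic maps into specially constructed targets, and the recent preprint \cite{NLS} for the energy-critical Schr\"odinger equation.
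\end{rem}

\begin{rem}[Method and novelty]
We use no modulation equations and no spectral information about instantons. Section~\ref{sec:global} rests on Waldron's observation that $F^+$ alone controls the flow \cite{Waldron16}. Proposition~\ref{prop:conv} is of the same type as the result of \cite{DW2}, and we do not claim it as new. Lemma~\ref{lem:integrable} is an application of Donaldson's method \cite{Don85}, and the complex description of instantons is from \cite{Don84}. The new points are that a tail adapted to any complex structure can be attached to a solution with an arbitrary earlier history (Proposition~\ref{prop:move}), and that the resulting moves are transitive on a dense open set of centered instantons (Proposition~\ref{prop:control}).
\end{rem}

\begin{rem}[Open questions]
We do not know whether Theorem~\ref{thm:main} holds for $2\leq r<2k$. The hypothesis $r\geq2k$ enters only through Lemma~\ref{lem:good}. We also do not know whether universality is generic among all finite-energy data near an instanton. Our results do not concern the harmonic map heat flow.
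\end{rem}

\subsection{Strategy of the proof}

Suppose that $F^+_{A_0}$ is small in $L^2$ and has some additional decay. Then the solution converges to an instanton $C$. We want to change this limit by a definite amount through an arbitrarily small change of $A_0$.

Fix a complex structure on $\R^4$. Changing the framing of $C$ at infinity by an element of $GL(r,\C)$ gives a new instanton $e^s(C)$, where $s$ is a bounded Hermitian field. We interpolate between $C$ and $e^s(C)$ on the annulus $R\leq|x|\leq R^2$, using a logarithmic cutoff. The resulting connection $C+b_R$ satisfies
\[
|F^+_{C+b_R}|\lesssim\frac{\mathbf 1_{\{R\leq|x|\leq R^2\}}}{|x|^2\log R},
\]
so its excess energy is $O(1/\log R)$. Its flow stays in one complex gauge orbit, and the maximum principle shows that the limit is exactly $e^s(C)$.

The datum $A_0+b_R$ need not define a holomorphic structure. We compare its flow with that of $C+b_R$. The $L^2$ distance between two solutions grows at a rate bounded by $\|F^+\|_{L^\infty}$, and for these solutions
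\[
\int_1^\infty\|F^+(t)\|_{L^\infty}dt\lesssim1\qquad\text{uniformly in }R.
\]
Hence the comparison holds for all time, and the limit from $A_0+b_R$ approaches $e^s(C)$ as $R\to\infty$. The next modification may use a different complex structure.

It remains to find which instantons can be reached. When $r\geq2k$, the moves act linearly on the four matrices in the ADHM data. The three complex structures generate a Lie algebra containing $\mathfrak{sl}(k^2-1,\mathbb H)$, which gives transitivity. A Baire category argument then combines infinitely many moves in one datum.

\section{Notation and preliminaries}

\subsection{Notation}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^4)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Implicit constants may depend on $r$ and on the number of derivatives taken. Further dependence is stated where it occurs. For a solution $A(t)$, set
\[
M_A(t)\coloneqq\|F^+_{A(t)}\|_\infty .
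\]
We say that $A_n\to A$ in $\cA$ if $\|A_n-A\|_{C^m}+\|F_{A_n}-F_A\|_{H^m}\to0$ for every $m$. This topology is completely metrizable. The function
\[
\kappa(A)\coloneqq(8\pi^2)^{-1}\big(\cE(A)-2\|F_A^+\|_2^2\big)
\]
is continuous on $\cA$ and equals the charge on instantons.

We identify $\R^4$ with $\C^2$ by $z_1=x_1+ix_2$, $z_2=x_3+ix_4$. For smooth $g:\R^4\to GL(r,\C)$, let $g(A)$ be the unitary connection with $\dbar_{g(A)}=g\circ\dbar_A\circ g^{-1}$. This extends the action of gauge transformations and preserves the condition $F^{0,2}=0$. We put $\widehat F\coloneqq i\Lambda F$, where $\Lambda$ is contraction with the K\"ahler form. Then $F^+=0$ if and only if $F^{0,2}=0$ and $\widehat F=0$.

\subsection{Instantons}

Every instanton extends to $S^4$ \cite{Uhlenbeck}, and hence is gauge equivalent to an element of $\cA$. Let $\cM_k$ be the space of gauge equivalence classes of instantons of charge $k$, with the topology of smooth convergence on $S^4$ modulo gauge.

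Let $X=(X_1,\ldots,X_4)$ be Hermitian $k\times k$ matrices, and let $P:\C^r\to\C^k$ and $Q:\C^k\to\C^r$ be linear. Set $B_1=X_1+iX_2$, $B_2=X_3+iX_4$, and
\[
\tau(X)\coloneqq\begin{pmatrix}B_1&-B_2^*\\B_2&B_1^*\end{pmatrix},\qquad
L\coloneqq(Q,P^*),\qquad
\cD_x\coloneqq\begin{pmatrix}\tau(X-x)\\L\end{pmatrix}:\C^{2k}\to\C^{2k+r}.
\]
Write $\cD_x=(\alpha_x,\beta_x^*)$ in block columns. We call $(X,L)$ \emph{ADHM data} if $\cD_x$ is injective for every $x$ and
\begin{equation}\label{eq:ADHM}
[B_1,B_2]+PQ=0,\qquad[B_1,B_1^*]+[B_2,B_2^*]+PP^*-Q^*Q=0 .
\end{equation}
The equations \eqref{eq:ADHM} say that $\cD_x^*\cD_x=1_2\otimes N_x$ for a $k\times k$ matrix $N_x$.

\begin{prop}[ADHM construction, {\cite{ADHM}, \cite[Chapter~3]{DK}, \cite{Osborn}}]\label{prop:ADHM}
The orthogonal projection of the trivial connection to $E_x=\ker\cD_x^*$ is an $SU(r)$ instanton $C$ of charge $k$. This gives a homeomorphism from ADHM data modulo $U(k)\times U(r)$ onto $\cM_k$. The holomorphic structure $\dbar_C$ is that of the bundle $\ker\beta/\operatorname{im}\alpha$. Moreover,
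\begin{equation}\label{eq:Osborn}
|F_C|^2=-\tfrac12\Delta^2\log\det N_x .
\end{equation}
\end{prop}

We record two consequences. With $\bar X=k^{-1}\tr X\in\R^4$, we have $\log\det N_x=k\log|x-\bar X|^2+O(|x|^{-2})$. Thus \eqref{eq:Osborn} shows that $\bar X$ is the center of $C$.

Next, every $\sigma\in SO(4)$ satisfies $\tau(\sigma x)=p\,\tau(x)\,q$ for some $p,q\in SU(2)$. Hence the rotated instanton $\sigma_*C$ has the data
\begin{equation}\label{eq:rotate}
\big(\sigma X,\ L(q\otimes1_k)\big).
\end{equation}

\begin{lem}[Convergence of instantons]\label{lem:top}
Let $C_n$ and $C$ be instantons of charge $k$.
\begin{enumerate}
\item[(a)] If $[C_n]\to[C]$ in $\cM_k$, then $d(C_n,C)\to0$.
\item[(b)] If $\|C_n-C\|_2\to0$, then $[C_n]\to[C]$ in $\cM_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the conformal invariance of the $L^2$ norm of two-forms.

In (b), $F_{C_n}\to F_C$ in distributions. The norms are equal, so the convergence is strong in $L^2$, and no energy concentrates on $S^4$. By Uhlenbeck compactness \cite[Section~4.4]{DK}, every subsequence has a further subsequence along which $u_n(C_n)$ converges smoothly on $S^4$ to an instanton $C'$. The identity $du_n=u_nC_n-u_n(C_n)u_n$ bounds $u_n$ in $H^1_{\rm loc}(\R^4)$. A limit $u$ satisfies $du=uC-C'u$, and is therefore smooth. Hence $[C']=[C]$.
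\end{proof}

We call two sets of ADHM data \emph{related} if, for some $h\in GL(k,\C)$ and $g\in GL(r,\C)$,
\begin{equation}\label{eq:related}
B_i'=hB_ih^{-1},\qquad P'=hPg^{-1},\qquad Q'=gQh^{-1}.
\end{equation}
Two instantons are \emph{adjacent} if they have related data after a common rotation of $\R^4$.

\begin{lem}[Change of framing]\label{lem:frame}
If $C$ and $C'$ have related data, then there is a smooth trace-free Hermitian field $s$ such that $e^s(C)$ is gauge equivalent to $C'$ and
\begin{equation}\label{eq:s}
|s|\lesssim1,\qquad|\nabla_C^js|\lesssim\langle x\rangle^{-2-j}\quad(j\geq1).
\end{equation}
The constants depend on the data.
\end{lem}

\begin{proof}
Put $G=\operatorname{diag}(h,h,g)$. By \eqref{eq:related}, $\alpha'=G\alpha h^{-1}$ and $\beta'=h\beta G^{-1}$. So $G$, followed by the orthogonal projection to $E'$, is a holomorphic isomorphism $\gamma:E\to E'$. Write $\gamma=ue^s$ with $u$ unitary and $s=\frac12\log\gamma^*\gamma$. Then $C'=u(e^s(C))$.

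Let $O_m$ denote a function whose $j$-th derivatives are $O(|x|^{-m-j})$ for all $j$. For large $|x|$, set $V=-(\tau(X-x)^*)^{-1}L^*=O_1$. A unitary frame of $E$ is
\[
e=\begin{pmatrix}V\\1\end{pmatrix}(1+V^*V)^{-1/2}.
\]
In this frame and the corresponding frame $e'$, we have $C=e^*de=O_3$ and $\gamma=e'^*Ge=g+O_2$. This proves \eqref{eq:s}.

Finally, $\tr F_C=\tr F_{C'}=0$ implies $\partial\dbar\tr s=0$. The bounded function $\tr s$ is therefore constant. Subtracting a constant scalar from $s$ does not change $e^s(C)$.
\end{proof}

\subsection{Local theory}

We use the following standard facts; see \cite{Struwe}, \cite[Section~6.3]{DK}, and \cite{Waldron16}.

\begin{prop}[Local existence and $\eps$-regularity]\label{prop:local}
For $A_0\in\cA$, there is a smooth solution of \eqref{eq:YM} on a maximal interval $[0,T_+)$, along which the norms \eqref{eq:class} are locally bounded in time. If $T_+<\infty$, then $\|\nabla_A^jF_A\|_\infty$ is unbounded for some $j$.

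Moreover, there is $\eps_1>0$ with the following property. If $\int_{|x-y|<\rho}|F_{A(t)}|^2dx\leq\eps_1$ for all $y\in\R^4$ and $t\in[t_1-\rho^2,t_1]$, then $\|\nabla_A^jF_{A(t_1)}\|_\infty\lesssim\rho^{-2-j}$ for all $j$.
\end{prop}

These references treat closed manifolds, but the $\eps$-regularity estimate is local. For existence on $\R^4$, the DeTurck system $\partial_tA=-D_A^*F_A-D_Ad^*A$ is a semilinear heat equation. One solves it in the spaces $C^m$ by Duhamel's formula and then applies a gauge transformation. The curvature solves a linear parabolic system with bounded coefficients, so it stays in $H^m$. Uniqueness follows from Lemma~\ref{lem:stab} below.

The Bianchi identity gives $\partial_tA=-2D_A^*F_A^+$, and
\begin{equation}\label{eq:energy}
\frac d{dt}\cE(A)=2\frac d{dt}\|F_A^+\|_2^2=-2\|\partial_tA\|_2^2 .
\end{equation}
In particular, $\kappa$ is conserved.

Write $F^+=\sum_{a=1}^3\omega_a\Phi_a$, where the $\omega_a$ are the standard self-dual forms and $\omega_1$ is the K\"ahler form. For a universal constant $c$ and cyclic $(a,a',a'')$, we have \cite{Waldron16,Waldron19}
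\begin{align}
(\partial_t+\nabla_A^*\nabla_A)\Phi_a&=c[\Phi_{a'},\Phi_{a''}],\label{eq:Phi}\\
(\partial_t+\nabla_A^*\nabla_A)\partial_tA&=F_A*\partial_tA,\label{eq:Adot}\\
\tfrac12\partial_t|F_A|^2+|\partial_tA|^2&=\partial_\mu\partial_\nu S_{\mu\nu},\qquad|S|\lesssim|F_A^+||F_A^-|.\label{eq:stress}
\end{align}
Here $*$ denotes a bilinear contraction, and $S_{\mu\nu}=\langle F_{\mu\lambda},F_{\nu\lambda}\rangle-\frac12\delta_{\mu\nu}|F|^2$.

\section{Decay and stability estimates}\label{sec:global}

Fix $\eps_0>0$, sufficiently small for Lemma~\ref{lem:decay} and with $2\eps_0^2<\eps$. Define
\[
\cU\coloneqq\{A\in\cA:\|F_A^+\|_2<\eps_0\},\qquad
\cS\coloneqq\{A\in\cU:F_A^+\in L^{5/4}\}.
\]
The set $\cU$ is open in $\cA$.

\subsection{Decay of the self-dual curvature}

\begin{lem}\label{lem:decay}
Let $A_0\in\cU$. Then $T_+=\infty$, and
\begin{equation}\label{eq:LpLq}
\|F^+_{A(t)}\|_q\lesssim t^{-2(\frac1p-\frac1q)}\|F^+_{A_0}\|_p,\qquad\tfrac54\leq p\leq4,\quad p\leq q\leq\infty .
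\end{equation}
Suppose also that $R\geq2$, $0\leq f_0\in L^{3/2}\cap L^\infty$, and
\[
|F_{A_0}^+|\leq f_0+K\frac{\mathbf 1_{\{R\leq|x|\leq R^2\}}}{|x|^2\log R}.
\]
Then
\begin{equation}\label{eq:L1}
\int_1^\infty M_A(t)\,dt\lesssim\|f_0\|_{3/2}+K .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1.} We show that $tM_A(t)\leq1$ on $[0,T_+)$. By \eqref{eq:Phi} and Kato's inequality, $f=|F_A^+|$ satisfies $\partial_tf\leq\Delta f+c_0f^2$ weakly. By \eqref{eq:energy}, $\|f(t)\|_2<\eps_0$. If the claimed bound holds up to time $t$, comparison on $[t/2,t]$ gives
\[
f(t)\leq2^{c_0}e^{\frac t2\Delta}f(t/2),\qquad\text{so}\qquad tM_A(t)\lesssim\eps_0 .
\]
For small $\eps_0$, the claim follows by continuity.

\textbf{Step 2.} Let $w$ solve the linear equation $\partial_tw=\Delta w+c_0fw$ with $0\leq w(0)\in L^p\cap L^\infty$. By the H\"older and Sobolev inequalities,
\[
\int fw^p\leq\|f\|_2\|w^{p/2}\|_4^2\lesssim\eps_0\|\nabla w^{p/2}\|_2^2 .
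\]
Thus $\|w(t)\|_p$ is nonincreasing for $\frac54\leq p\leq4$, if $\eps_0$ is small. Step~1 gives $w(t)\leq2^{c_0}e^{\frac t2\Delta}w(t/2)$. Therefore,
\begin{equation}\label{eq:linear}
\|w(t)\|_q\lesssim t^{-2(\frac1p-\frac1q)}\|w(0)\|_p .
\end{equation}
Since $f(0)\leq w(0)$ implies $f\leq w$, this proves \eqref{eq:LpLq} on $[0,T_+)$.

\textbf{Step 3.} We prove that $T_+=\infty$. Test \eqref{eq:stress} against a cutoff $\varphi$ at scale $\rho$. Then
\[
\frac d{dt}\int\varphi|F_A|^2\lesssim\rho^{-2}M_A\int_{\operatorname{supp}\varphi}|F_A|\lesssim M_A\,\cE(A_0)^{1/2}.
\]
Hence, for $t\geq t_0$,
\begin{equation}\label{eq:noconc}
\sup_y\int_{|x-y|<\rho}|F_{A(t)}|^2dx\lesssim\rho^4\|F_{A(t_0)}\|_\infty^2+\cE(A_0)^{1/2}\int_{t_0}^tM_A .
\end{equation}
Suppose that $M_A$ is integrable near $T_+$. Choosing first $t_0$ and then $\rho$, we make the left side smaller than $\eps_1$ on $[t_0,T_+)$. By Proposition~\ref{prop:local}, all $\nabla_A^jF_A$ are then bounded up to $T_+$. If $T_+$ were finite, Step~1 would give this integrability, a contradiction.

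\textbf{Step 4.} We prove \eqref{eq:L1} by superposition. The solution $w$ with datum $f_0$ contributes $O(\|f_0\|_{3/2})$, by \eqref{eq:linear} with $p=\frac32$. For the datum $|x|^{-2}\mathbf 1_{\{\rho\leq|x|\leq2\rho\}}$, the choices $p=4$ and $p=\frac32$ give
\[
\|w(t)\|_\infty\lesssim\rho^{-2}\min\big\{(\rho^2/t)^{1/2},(\rho^2/t)^{4/3}\big\}.
\]
The time integral of the right side is bounded independently of $\rho$. The annulus $R\leq|x|\leq R^2$ is covered by $O(\log R)$ such shells, and \eqref{eq:L1} follows.
\end{proof}

\begin{prop}[Convergence under additional decay]\label{prop:conv}
Let $A_0\in\cS$. Then $M_A\in L^1(0,\infty)$, and there is an instanton $A_\infty\in\cA$ of charge $\kappa(A_0)$ such that $A(t)-A_\infty$ belongs to $H^m$ for all $t\geq0$ and tends to zero in $H^m$, for every $m$.
\end{prop}

\begin{proof}
By \eqref{eq:LpLq}, $M_A(t)\lesssim t^{-8/5}$ and $\|F^+_{A(t)}\|_2\lesssim t^{-3/5}$. Here the constants depend on $A_0$. In particular $M_A$ is integrable, so the argument following \eqref{eq:noconc} bounds all $\nabla_A^jF_A$ uniformly in time.

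Energy estimates for the linear equation \eqref{eq:Adot} then give
\[
\|\nabla_A^j\partial_tA(t)\|_2^2\lesssim\int_{t-1}^t\|\partial_tA\|_2^2 .
\]
Combining this with \eqref{eq:energy}, we obtain for $t\geq2$
\[
\int_t^{2t}\|\nabla_A^j\partial_tA\|_2\lesssim t^{1/2}\|F^+_{A(t-1)}\|_2\lesssim t^{-1/10}.
\]
Thus $\nabla_A^j\partial_tA\in L^1_tL^2_x$ for all $j$. By the Kato and Sobolev inequalities, the same holds in $L^1_tL^\infty_x$.

If $A(t)$ is bounded in $C^{m-1}$, these estimates show that $\|\partial_tA\|_{C^m}+\|\partial_tA\|_{H^m}$ is integrable. By induction on $m$, $A(t)-A_0$ converges in every $C^m$ and $H^m$. The limit $A_\infty$ lies in $\cA$, has $F^+=0$, and has the same value of $\kappa$.
\end{proof}

From now on, $A_\infty$ denotes the limit of the solution with datum $A_0\in\cS$, and similarly for other letters.

\subsection{Stability}

The next estimate requires no gauge fixing and does not involve $F^-$.

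\begin{lem}[$L^2$ stability]\label{lem:stab}
Let $A$ and $A'$ be solutions as in Proposition~\ref{prop:local}, and let $\zeta=e^{-\delta\langle x\rangle}$ with $0\leq\delta\leq1$. For $t\geq t_0$ and a universal constant $c_1$,
\[
\|\zeta(A'-A)(t)\|_2\leq\exp\bigg(c_1\int_{t_0}^t(\delta^2+M_A+M_{A'})\bigg)\|\zeta(A'-A)(t_0)\|_2 .
\]
\end{lem}

\begin{proof}
It suffices to treat $\delta>0$ and then let $\delta\to0$. Put $a=A'-A$ and $G=F_{A'}-F_A$. Then
\[
D_{A'}a=G+a\wedge a,\qquad D_Aa=G-a\wedge a .
\]
Since $\partial_ta=-2(D_{A'}^*F_{A'}^+-D_A^*F_A^+)$, integration by parts gives
\begin{align*}
\frac12\frac d{dt}\int\zeta^2|a|^2
={}&-2\int\zeta^2|G^+|^2-2\int\zeta^2\langle F_{A'}^++F_A^+,a\wedge a\rangle\\
&-4\int\zeta\langle G^+,d\zeta\wedge a\rangle .
\end{align*}
We use $|d\zeta|\leq\delta\zeta$ to absorb $G^+$ in the last term, and apply Gronwall's inequality.
\end{proof}

\begin{lem}[Continuous dependence]\label{lem:cont}
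Let $A_0^n\to A_0$ in $\cU$, and let $T<\infty$. Then $d(A^n(T),A(T))\to0$, and
\begin{equation}\label{eq:increment}
A^n(T)-A_0^n\to A(T)-A_0\quad\text{in }L^2 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:LpLq} with $p=4$, the integrals $\int_0^TM_{A^n}$ are bounded. Lemma~\ref{lem:stab} with $\delta=1$ gives $e^{-\langle x\rangle}(A^n-A)\to0$ in $L^2$, uniformly on $[0,T]$.

It follows that $F_{A^n(T)}\rightharpoonup F_{A(T)}$ weakly in $L^2(\R^4)$, and $\partial_tA^n\rightharpoonup\partial_tA$ weakly in $L^2([0,T]\times\R^4)$. By \eqref{eq:energy},
\[
\|F_{A^n(T)}\|_2^2+2\int_0^T\|\partial_tA^n\|_2^2=\cE(A_0^n)\to\cE(A_0).
\]
The same identity holds for $A$, so both convergences are strong. This proves the two assertions.
\end{proof}

\section{Modification of the initial tail}

In this section we show that the limit $A_\infty$ can be moved arbitrarily close to any adjacent instanton by a small change of $A_0$.

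\subsection{Integrable data}

\begin{lem}\label{lem:integrable}
Let $C\in\cA$ be an instanton, and let $\gamma:\R^4\to SL(r,\C)$ be smooth and equal to the identity outside a compact set. If $A_0=\gamma(C)\in\cU$, then $A_0\in\cS$ and $A_\infty$ is gauge equivalent to $C$.
\end{lem}

\begin{proof}
The form $F_{A_0}^+$ has compact support, so $A_0\in\cS$. Since $F_{A_0}^{0,2}=0$, we have $\Phi_2=\Phi_3=0$ initially. By \eqref{eq:Phi}, this pair solves a homogeneous linear system, so it vanishes for all time. Then \eqref{eq:Phi} gives $|\widehat F(t)|\leq e^{t\Delta}|\widehat F(0)|$, and hence
\begin{equation}\label{eq:Green}
\int_0^\infty|\widehat F(t,x)|\,dt\lesssim\int\frac{|\widehat F(0,y)|}{|x-y|^2}\,dy\to0\qquad\text{as }|x|\to\infty .
\end{equation}

By the K\"ahler identities, the flow reads $\partial_tA^{0,1}=\dbar_A\widehat F$. Let $\partial_tg=-\widehat Fg$ with $g(0)=1$. Then $g^{-1}\circ\dbar_A\circ g$ is constant in time, so $A(t)=g(t)(A_0)$. Since $M_A\in L^1$, $g(t)$ converges uniformly to an invertible $g_\infty$. By \eqref{eq:Green}, $g_\infty\to1$ at spatial infinity.

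The field $\psi=g_\infty\gamma$ satisfies $\dbar_{A_\infty}\circ\psi=\psi\circ\dbar_C$. It is thus a smooth holomorphic section of the homomorphism bundle, on which $C$ and $A_\infty$ induce an anti-self-dual connection $\nabla$. The Weitzenb\"ock formula gives $\nabla^*\nabla\psi=0$, so $\tr\psi^*\psi$ is subharmonic. It tends to $r$ at infinity, and is therefore at most $r$.

The same holds for $\psi^{-1}$. Hence $\tr\big(\psi^*\psi+(\psi^*\psi)^{-1}\big)\leq2r$, which forces $\psi$ to be unitary.
\end{proof}

\subsection{Change of the limit}

Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Let $C\in\cA$ be an instanton, and let $s$ be as in Lemma~\ref{lem:frame}. For $R\geq2$, define
\begin{equation}\label{eq:tail}
\chi_R(x)\coloneqq\chi\Big(\frac{\log|x|}{\log R}\Big),\qquad b_R\coloneqq e^{\chi_Rs}(C)-C .
\end{equation}

\begin{lem}[Estimates for the tail]\label{lem:tail}
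Let $A_0\in\cS$, and assume that $A_0-C\in H^m$ for all $m$. Then $A_0^R\coloneqq A_0+b_R$ belongs to $\cS$ for large $R$, and $A_0^R\to A_0$ in $\cA$. Moreover,
\begin{equation}\label{eq:uniform}
\limsup_{R\to\infty}\int_1^\infty M_{A^R}(t)\,dt<\infty .
\end{equation}
\end{lem}

\begin{proof}
Constants in this proof depend on $C$ and $s$, but not on $R$. Set
\[
\theta_R\coloneqq(\log R)^{-1}\mathbf 1_{\{R\leq|x|\leq R^2\}}+|x|^{-2}\mathbf 1_{\{|x|\geq R\}} .
\]
By \eqref{eq:s}, $|\nabla_C^j(\chi_Rs)|\lesssim|x|^{-j}\theta_R$ for $j\geq1$. Since $b_R^{0,1}=e^{\chi_Rs}\dbar_C(e^{-\chi_Rs})$ and $F_{C+b_R}-F_C=D_Cb_R+b_R\wedge b_R$, we get
\begin{equation}\label{eq:b}
|\nabla_C^jb_R|\lesssim|x|^{-1-j}\theta_R,\qquad|\nabla_C^j(F_{C+b_R}-F_C)|\lesssim|x|^{-2-j}\theta_R .
\end{equation}
The connection $C+b_R$ equals $C$ for $|x|\leq R$ and $e^s(C)$ for $|x|\geq R^2$. Both are instantons, so
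\begin{equation}\label{eq:Fplus}
|F^+_{C+b_R}|\lesssim\frac{\mathbf 1_{\{R\leq|x|\leq R^2\}}}{|x|^2\log R}.
\end{equation}

With $a=A_0-C$, we have
\begin{equation}\label{eq:split}
F_{A_0^R}=F_{A_0}+(F_{C+b_R}-F_C)+a\wedge b_R+b_R\wedge a .
\end{equation}
Note that $\||x|^{-2}\theta_R\|_2^2\lesssim1/\log R$. Since $C\in\cA$, \eqref{eq:b} and \eqref{eq:split} show that $A_0^R\to A_0$ in $\cA$. In particular, $A_0^R\in\cU$ for large $R$.

By \eqref{eq:b}, $b_R\in L^{10/3}$ and $\|b_R\|_6\to0$. As $a\in L^2$, the product $|a||b_R|$ lies in $L^{5/4}$ and tends to zero in $L^{3/2}$. The first fact gives $A_0^R\in\cS$. The second, together with \eqref{eq:Fplus} and \eqref{eq:split}, allows us to apply \eqref{eq:L1} with $f_0$ a multiple of $|F_{A_0}^+|+|a||b_R|$. This proves \eqref{eq:uniform}.
\end{proof}

\begin{prop}[Change of the limit]\label{prop:move}
Let $A_0\in\cS$ with $\kappa(A_0)=k$, and let $C'$ be adjacent to $A_\infty$. Then there are $A_0^n\in\cS$ such that $A_0^n\to A_0$ in $\cA$ and $[A_\infty^n]\to[C']$ in $\cM_k$.
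\end{prop}

\begin{proof}
After a rotation, we may assume that $C\coloneqq A_\infty$ and $C'$ have related data. Define $b_R$ by \eqref{eq:tail}, and consider the two data
\[
A_0^R\coloneqq A_0+b_R,\qquad\td A_0^R\coloneqq C+b_R .
\]
By Proposition~\ref{prop:conv}, Lemma~\ref{lem:tail} applies to both.

\textbf{Step 1.} We identify the limit of $\td A^R$. By \eqref{eq:s}, $e^s(C)\in\cA$. Also
\[
\td A_0^R=e^{(\chi_R-1)s}\big(e^s(C)\big),
\]
and $(\chi_R-1)s$ has compact support. Lemma~\ref{lem:integrable} gives a gauge transformation $u_R$ such that $u_R(\td A_\infty^R)=e^s(C)$.

\textbf{Step 2.} We compare the solutions at a fixed time $T\geq1$. Write
\[
A^R(T)-\td A^R(T)=\big(A^R(T)-A_0^R\big)-\big(\td A^R(T)-\td A_0^R\big)+(A_0-C).
\]
We apply \eqref{eq:increment} to $A_0^R\to A_0$ and to $\td A_0^R\to C$. Since $C$ is stationary,
\[
A^R(T)-\td A^R(T)\to A(T)-C\quad\text{in }L^2\quad\text{as }R\to\infty .
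\]

\textbf{Step 3.} We propagate this estimate to infinite time. By Lemma~\ref{lem:stab} with $\delta=0$ and \eqref{eq:uniform}, there is a constant $K$, independent of $T\geq1$, such that
\[
\limsup_{R\to\infty}\|A_\infty^R-\td A_\infty^R\|_2\leq K\|A(T)-C\|_2 .
\]
The right side tends to zero as $T\to\infty$. Hence $\|u_R(A_\infty^R)-e^s(C)\|_2\to0$.

The charge of $A_\infty^R$ is the integer $\kappa(A_0^R)$, which tends to $k$ and so equals $k$ for large $R$. Lemma~\ref{lem:top}(b) now gives $[A_\infty^R]\to[e^s(C)]=[C']$.
\end{proof}

\section{Construction of the solutions}

\subsection{Controllability}

In this subsection, $k\geq2$ and $r\geq2k$. Let $\mathfrak h$ be the space of trace-free Hermitian $k\times k$ matrices, and let $X^0\in\R^4\otimes\mathfrak h$ be the trace-free part of $X$. We call ADHM data $(X,L)$ \emph{good} if $L$ is injective and $X^0\neq0$. This is an open condition.

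Identify $\R^4$ with $\mathbb H$, and let $\sI_1,\sI_2,\sI_3$ be left multiplication by the quaternion units. Thus $\sI_1$ is our complex structure. An \emph{elementary map} is a linear map of the form
\[
X\mapsto\exp(\sI_a\otimes\ad\xi)X,\qquad a\in\{1,2,3\},\quad\xi\in\mathfrak{su}(k).
\]
It preserves $\bar X$ and acts invertibly on $X^0$. The next two lemmas are linear algebra; we prove them in Appendix~\ref{app}.

\begin{lem}[Good data]\label{lem:good}
The following hold.
\begin{enumerate}
\item[(a)] Every $X$ with $X^0\neq0$ is part of good data $(X,L)$.
\item[(b)] If $(X,L)$ is good and $X_n\to X$, then there are $L_n\to L$ such that $(X_n,L_n)$ is good for large $n$.
\item[(c)] Good data with $\bar X=0$ are dense among all ADHM data with $\bar X=0$.
\item[(d)] If $(X,L)$ and $(X',L')$ are good and $X'$ is the image of $X$ under an elementary map, then the two instantons are adjacent.
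\end{enumerate}
\end{lem}

\begin{lem}[Transitivity]\label{lem:trans}
Any two nonzero elements of $\R^4\otimes\mathfrak h$ are connected by a finite composition of elementary maps.
\end{lem}

Let $\cM_k^*\subset\cM_k$ be the set of classes with good data and center zero. Define
\[
\cF^*\coloneqq\{A_0\in\cS:[A_\infty]\in\cM_k^*\}.
\]

\begin{prop}[Controllability]\label{prop:control}
For every $A_0\in\cF^*$ and $p\in\cM_k^*$, there are $A_0^n\in\cF^*$ such that $A_0^n\to A_0$ in $\cA$ and $[A_\infty^n]\to p$.
\end{prop}

\begin{proof}
Call good data \emph{reachable} if their class is the limit of $[A_\infty^n]$ for some sequence $A_0^n\in\cS$ with $A_0^n\to A_0$. The data of $A_\infty$ are reachable.

We claim that if $(X,L)$ is reachable, $\Theta$ is an elementary map, and $(\Theta X,L')$ is good, then $(\Theta X,L')$ is reachable. Take a sequence $A_0^n$ for $(X,L)$. By Proposition~\ref{prop:ADHM}, we can choose data $(X_n,L_n)$ for $A_\infty^n$ that converge to $(X,L)$. They are good for large $n$.

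Lemma~\ref{lem:good}(b) provides good data $(\Theta X_n,L_n')\to(\Theta X,L')$. By Lemma~\ref{lem:good}(d), the corresponding instantons are adjacent to $A_\infty^n$. We apply Proposition~\ref{prop:move} to each $A_0^n$ and take a diagonal sequence. This proves the claim.

By Lemma~\ref{lem:trans}, a finite chain of elementary maps leads from the matrices $X$ of $A_\infty$ to those of $p$. We complete the intermediate matrices to good data by Lemma~\ref{lem:good}(a). The claim then gives $A_0^n\in\cS$ with $A_0^n\to A_0$ and $[A_\infty^n]\to p$.

For large $n$, the limits $A_\infty^n$ have good data, and their centers $x_n$ tend to zero. Translations act continuously on $\cA$ and commute with the flow. Hence $A_0^n(\cdot+x_n)$ is the required sequence in $\cF^*$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:SU2}}

Both theorems follow from the next lemma, which holds for any $r\geq2$.

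\begin{lem}\label{lem:Baire}
Let $\cF\subset\cS$ be a nonempty set on which $\kappa=k$, and let $\mathcal K\subset\cM_k$ be nonempty. Assume that for every $A_0\in\cF$ and $p\in\mathcal K$ there are $A_0^n\in\cF$ with $A_0^n\to A_0$ and $[A_\infty^n]\to p$. Then there is $A_0\in\cU$ such that
\[
\cE(A_0)<8\pi^2k+\eps,\qquad\cE(A(t))\to8\pi^2k,
\]
and $\omega(A)$ contains every instanton whose class lies in the closure of $\mathcal K$.
\end{lem}

\begin{proof}
Let $\mathcal Z$ be the closure of $\cF$ in $\cU$. It is a closed subset of an open subset of a complete metric space, and hence a Baire space. All solutions with data in $\mathcal Z$ are global by Lemma~\ref{lem:decay}. Choose instantons $C^j$ whose classes are dense in $\mathcal K$, and set
\[
\mathcal O_{j,l}\coloneqq\{A_0\in\mathcal Z:\ d(A(t),C^j)<1/l\ \text{ for some }t>l\}.
\]

This set is open in $\mathcal Z$ by Lemma~\ref{lem:cont}. To see that it is dense, let $A_0\in\cF$, and take $A_0^n\to A_0$ in $\cF$ with $[A_\infty^n]\to[C^j]$. By Lemma~\ref{lem:top}(a), $d(A_\infty^n,C^j)<1/l$ for large $n$. By Proposition~\ref{prop:conv}, $d(A^n(t),A_\infty^n)\to0$ as $t\to\infty$. Thus $A_0^n\in\mathcal O_{j,l}$ for large $n$.

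Take $A_0\in\bigcap_{j,l}\mathcal O_{j,l}$. Then $\omega(A)$ contains every $C^j$. It is closed for $d$, so it contains the closure of $\mathcal K$ by Lemma~\ref{lem:top}(a).

Since $\kappa=k$ on $\mathcal Z$, we have $\cE(A_0)<8\pi^2k+2\eps_0^2$. Finally, $\cE(A(t))$ is monotone and tends to $8\pi^2k$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\cF^*$ is nonempty, since it contains instantons by Lemma~\ref{lem:good}(a). By Proposition~\ref{prop:control}, we can apply Lemma~\ref{lem:Baire} with $\cF=\cF^*$ and $\mathcal K=\cM_k^*$. By Lemma~\ref{lem:good}(c), the closure of $\cM_k^*$ contains every class centered at the origin.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
Choose $t_n>n$ with $d(A(t_n),C_n)<1/n$. Then $|F_{A(t_n)}|^2-|F_{C_n}|^2\to0$ in $L^1$.

For \eqref{eq:measures}, let $C_n$ be a direct sum of $k$ charge-one instantons in $SU(2)^k\subset SU(r)$, with centers $a_i$ and sizes $\rho_i$. Its energy density is $\sum_i48\rho_i^4(\rho_i^2+|x-a_i|^2)^{-4}$. Take $\rho_i=1/n$ for $i\leq j$ and $\rho_i=1$ for $i>j$.
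\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SU2}]
Let $\mathbf e=(1,\ldots,1)^T\in\C^k$. The instanton $C_\rho$ has the data
\begin{equation}\label{eq:tHooft}
X_\mu=\operatorname{diag}(a_{1,\mu},\ldots,a_{k,\mu}),\qquad P=\rho\,(\mathbf e,0),\qquad Q=\rho\,(0,\mathbf e)^T .
\end{equation}
These satisfy \eqref{eq:ADHM}. Since the $a_i$ are distinct,
\[
\det N_x=\prod_i|x-a_i|^2\Big(1+\rho^2\sum_i|x-a_i|^{-2}\Big)
\]
is a positive polynomial. The data for $\rho$ and $\rho'$ are related, with $h=1$ and $g=\operatorname{diag}(\rho/\rho',\rho'/\rho)$.

Let $\cF$ consist of the connections $\gamma(C)\in\cU$, where $C\in\cA$ is gauge equivalent to some $C_\rho$ and $\gamma$ is as in Lemma~\ref{lem:integrable}. By that lemma, $\cF\subset\cS$, and the limit from $\gamma(C)$ has class $[C]$.

Given $A_0=\gamma(C)\in\cF$ and $\rho'>0$, choose $s$ by Lemma~\ref{lem:frame} so that $[e^s(C)]=[C_{\rho'}]$. The difference $A_0-C$ has compact support, so Lemma~\ref{lem:tail} gives $A_0+b_R\to A_0$. For large $R$, we have $\gamma=1$ near the support of $\chi_R$. Hence
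\[
A_0+b_R=\big(\gamma e^{(\chi_R-1)s}\big)\big(e^s(C)\big)\in\cF,
\]
and the limit from this datum has class exactly $[C_{\rho'}]$.

Lemma~\ref{lem:Baire} with $\mathcal K=\{[C_\rho]:\rho>0\}$ now gives a solution with $C_\rho\in\omega(A)$ for all $\rho$. As $\rho\to0$, $\log\det N_x\to\sum_i\log|x-a_i|^2$ in $L^1_{\rm loc}$. By \eqref{eq:Osborn}, $|F_{C_\rho}|^2dx\rightharpoonup8\pi^2\sum_i\delta_{a_i}$. We conclude by choosing $t_n'>n$ with $d(A(t_n'),C_{1/n})<1/n$.
\end{proof}

\appendix
\section{Proofs of the algebraic lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Let $\nu(X)$ be the part of $\tau(X)^*\tau(X)$ that is trace-free in the $\C^2$ factor. The equations \eqref{eq:ADHM} say that $L^*L+\nu(X)$ has the form $1_2\otimes N$.

Suppose that $\Gamma$ is a positive definite $2k\times2k$ matrix and that $\Gamma+\nu(X)$ has this form. Let $U:\C^{2k}\to\C^r$ be an isometry, which exists because $r\geq2k$. Then $L=U\Gamma^{1/2}$ is injective, so $(X,L)$ are ADHM data.

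For (a), take $\Gamma=\lambda-\nu(X)$ with $\lambda$ large. For (b) and (c), write the given $L$ as $U(L^*L)^{1/2}$ and keep $U$. In (b), take
\[
\Gamma_n=L^*L+\nu(X)-\nu(X_n).
\]
In (c), take $\Gamma=L^*L+\delta+\nu(X)-\nu(X')$, where $X'\neq0$ is trace-free and $|X'-X|\ll\delta\ll1$.

We turn to (d). Each $\sI_a$ is conjugate to $\sI_1$ in $SO(4)$, and rotations preserve good data by \eqref{eq:rotate}. We may therefore assume that $a=1$. The operator $\sI_1\otimes\ad\xi$ acts by $B_i\mapsto[i\xi,B_i]$. Thus $B_i'=hB_ih^{-1}$ with $h=e^{i\xi}$.

Put $P_1=hP$ and $Q_1=Qh^{-1}$. By \eqref{eq:ADHM}, $P_1Q_1=P'Q'$. Since $L$ and $L'$ are injective, $P_1,P'$ are surjective and $Q_1,Q'$ are injective. We must find $g\in GL(r,\C)$ with
\[
gQ_1=Q',\qquad P'g=P_1 .
\]

Write $\C^k=W\oplus W'$ with $W=\ker P_1Q_1$. Define $g$ on $Q_1W$ by $gQ_1=Q'$, and extend it to an isomorphism $\ker P_1\to\ker P'$. The map $P_1Q_1=P'Q'$ is injective on $W'$. So we can choose right inverses $J_1$ of $P_1$ and $J'$ of $P'$ such that $J_1P_1Q_1=Q_1$ and $J'P'Q'=Q'$ on $W'$. Set $gJ_1=J'$. Since $\C^r=\ker P_1\oplus\operatorname{im}J_1$, this defines an isomorphism $g$, and both identities hold.
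\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trans}]
Let $\mathfrak l$ be the Lie algebra generated by the operators $\sI_a\otimes\ad\xi$ on $\R^4\otimes\mathfrak h$. For $S,S'\in\operatorname{End}\mathfrak h$ and cyclic $(a,a',a'')$, the quaternion relations give
\begin{align}
[\sI_a\otimes S,\sI_a\otimes S']&=-1\otimes[S,S'],\label{eq:br1}\\
[\sI_{a'}\otimes S,\sI_{a''}\otimes S']&=\sI_a\otimes(SS'+S'S).\label{eq:br2}
\end{align}
By \eqref{eq:br1} and $[\mathfrak{su}(k),\mathfrak{su}(k)]=\mathfrak{su}(k)$, we have $1\otimes\ad\xi\in\mathfrak l$ for all $\xi$.

Let $\mathfrak m$ be the space of $S$ such that $\sI_a\otimes S\in\mathfrak l$ for $a=1,2,3$. It contains every $\ad\xi$. If $S\in\mathfrak m$, then bracketing with $1\otimes\ad\xi$ shows that $[\ad\xi,S]\in\mathfrak m$. By \eqref{eq:br2}, also $(\ad\xi)S+S(\ad\xi)\in\mathfrak m$. Hence $(\ad\xi)S\in\mathfrak m$.

It follows that $\mathfrak m$ contains the associative algebra generated by the $\ad\xi$. This algebra contains the Casimir operator, which is a nonzero scalar. It acts irreducibly on $\mathfrak h\otimes\C=\mathfrak{sl}(k,\C)$. By Burnside's theorem, $\mathfrak m=\operatorname{End}\mathfrak h$. Using \eqref{eq:br1} again, we get $1\otimes S\in\mathfrak l$ for every trace-free $S$.

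Identify $\R^4\otimes\mathfrak h$ with $\mathbb H^n$, where $n=k^2-1\geq3$. We have shown that $\mathfrak l$ contains all quaternionic matrices whose trace has zero real part. Given $Y\neq0$ and $Y'$ in $\mathbb H^n$, some quaternionic matrix sends $Y$ to $Y'$. We can adjust its real trace on a complement of $Y\mathbb H$. Thus $\mathfrak lY=\mathbb H^n$.

The linear vector fields $\sI_a\otimes\ad\xi$ and their brackets therefore span every tangent space of the connected manifold $\mathbb H^n\setminus\{0\}$. By the Chow--Rashevskii theorem \cite{Chow}, any two points are joined by finitely many of their flows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHM} M.~F. Atiyah, V.~G. Drinfeld, N.~J. Hitchin, and Yu.~I. Manin, Construction of instantons, \emph{Phys. Lett. A} 65 (1978), 185--187.

\bibitem{Chow} W.-L. Chow, \"Uber Systeme von linearen partiellen Differentialgleichungen erster Ordnung, \emph{Math. Ann.} 117 (1939), 98--105.

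\bibitem{DW1} A. Dayaprema and A. Waldron, Parabolic gap theorems for the Yang--Mills energy, arXiv:2412.21050.

\bibitem{DW2} A. Dayaprema and A. Waldron, Convergence of the Yang--Mills flow on ALE gravitational instantons, arXiv:2605.10814.

\bibitem{Don84} S.~K. Donaldson, Instantons and geometric invariant theory, \emph{Comm. Math. Phys.} 93 (1984), 453--460.

\bibitem{Don85} S.~K. Donaldson, Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles, \emph{Proc. London Math. Soc.} 50 (1985), 1--26.

\bibitem{DK} S.~K. Donaldson and P.~B. Kronheimer, \emph{The Geometry of Four-Manifolds}, Oxford University Press, 1990.

\bibitem{GNT} S. Gustafson, K. Nakanishi, and T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$, \emph{Comm. Math. Phys.} 300 (2010), 205--242.

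\bibitem{JL} J. Jendrej and A. Lawrie, Bubble decomposition for the harmonic map heat flow in the equivariant case, \emph{Calc. Var. Partial Differential Equations} 62 (2023), Paper No.~264.

\bibitem{JLS} J. Jendrej, A. Lawrie, and W. Schlag, Continuous in time bubble decomposition for the harmonic map heat flow, \emph{Forum Math. Pi} 13 (2025), Paper No.~e4.

\bibitem{OT} S.-J. Oh and D. Tataru, The Yang--Mills heat flow and the caloric gauge, \emph{Ast\'erisque} 436 (2022).

\bibitem{Osborn} H. Osborn, Calculation of multi-instanton determinants, \emph{Nuclear Phys. B} 159 (1979), 497--511.

\bibitem{PY} P. Pol\'a\v cik and E. Yanagida, On bounded and unbounded global solutions of a supercritical semilinear heat equation, \emph{Math. Ann.} 327 (2003), 745--771.

\bibitem{Schlatter} A. Schlatter, Long-time behaviour of the Yang--Mills flow in four dimensions, \emph{Ann. Global Anal. Geom.} 15 (1997), 1--25.

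\bibitem{SWZ} Y. Sire, J. Wei, and Y. Zheng, Infinite time bubbling for the $SU(2)$ Yang--Mills heat flow on $\R^4$, arXiv:2208.13875.

\bibitem{SWZZ} Y. Sire, J. Wei, Y. Zheng, and Y. Zhou, Global oscillatory solutions for the Yang--Mills heat flow, arXiv:2601.21017.

\bibitem{Struwe} M. Struwe, The Yang--Mills flow in four dimensions, \emph{Calc. Var. Partial Differential Equations} 2 (1994), 123--150.

\bibitem{Topping} P. Topping, Winding behaviour of finite-time singularities of the harmonic map heat flow, \emph{Math. Z.} 247 (2004), 279--302.

\bibitem{Uhlenbeck} K. Uhlenbeck, Removable singularities in Yang--Mills fields, \emph{Comm. Math. Phys.} 83 (1982), 11--29.

\bibitem{Waldron16} A. Waldron, Instantons and singularities in the Yang--Mills flow, \emph{Calc. Var. Partial Differential Equations} 55 (2016), Paper No.~113.

\bibitem{Waldron19} A. Waldron, Long-time existence for Yang--Mills flow, \emph{Invent. Math.} 217 (2019), 1069--1147.

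\bibitem{NLS} Shape oscillations and fixed-profile decompositions for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation, preprint, arXiv:2612.50874.

\end{thebibliography}

\end{document}
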